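# Maximal fluctuation of internal DLA in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study internal diffusion limited aggregation on $\mathbb Z^2$, a growth model whose interface fluctuates like a log-correlated Gaussian field. The largest deviation of a cluster of area $\pi r^2$ from the disc of radius $r$ was known to lie between $c\sqrt{\log r}$ and $C\log r$. We determine it up to a tight error: the outradius exceeds $r$, and the inradius falls short of $r$, by
$$\frac1{\sqrt\pi}\Big(\log r-\frac34\log\log r\Big)+O(1).$$
This is the centering, Bramson's correction included, of the maximum of a one-dimensional log-correlated Gaussian field.

## 1 Introduction

Madaule [17] proved that the maximum of a star scale invariant Gaussian field on $[0,1]^d$, cut off at variance $t$, converges in law once centered by
$$\sqrt{2d}\,t-\frac3{2\sqrt{2d}}\log t. \tag{1.1}$$
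The second term first appeared in Bramson's work on branching Brownian motion [4]. Other Gaussian fields are treated in [5, 7]. Following Carpentier and Le Doussal [6], one expects (1.1) to hold far beyond the Gaussian setting. This has been confirmed in a number of models, for instance for random unitary matrices [19].

Here we establish (1.1) for a growth model. Internal diffusion limited aggregation (internal DLA) was introduced by Meakin and Deutch [18], whose simulations suggested logarithmic fluctuations. Lawler, Bramson and Griffeath [16] proved that the limit shape is a disc, and Lawler [15] obtained a polynomial error bound. Jerison, Levine and Sheffield [11] and Asselah and Gaudillière [2] reduced the error to $O(\log r)$. In [12] the averaged fluctuations were shown to converge to a variant of the Gaussian free field. To our knowledge the best lower bound on the maximal fluctuation is of order $\sqrt{\log r}$ [3], so that even its order of magnitude was unknown in the plane.

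We prove that this order is $\log r$, and we identify the leading constant, the $\log\log r$ correction and the size of the remainder. The cluster has no decomposition into independent scales. We replace it by martingales attached to harmonic functions, and by a local regularity estimate that remains valid after tilting by these martingales.

The first subsection states the result, and the second describes the proof.

### 1.1 Internal DLA on the square lattice

We view $\mathbb Z^2$ as a subset of $\mathbb C$ and put $B(x,\varrho):=\{x'\in\mathbb Z^2:|x'-x|\le\varrho\}$. Let $A(0):=\emptyset$. For $t\ge1$, the $t$-th particle performs a simple random walk from $0$ until it first stands outside $A(t-1)$. It settles at that site $X_t$, and $A(t):=A(t-1)\cup\{X_t\}$. Let $(\mathcal F_t)$ be the filtration of the successive walks, and set
$$r_t:=\sqrt{t/\pi},\qquad R^+(n):=\max_{x\in A(n)}|x|,\qquad R^-(n):=\min_{x\notin A(n)}|x| .$$
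The only result on internal DLA that we take from the literature is the following.

**Theorem A ([11]).** *There is a constant $C$ such that, almost surely, for all large $t$,*
$$B(0,r_t-C\log t)\subset A(t)\subset B(0,r_t+C\log t).$$

The Gaussian limit of [12] suggests that the displacements of the interface in directions $\theta$ and $\theta'$ have covariance $-\frac1{2\pi}\log|\theta-\theta'|+O(1)$. Formula (1.1) with $d=1$ and $t=\log r_n$, divided by $\sqrt{2\pi}$, then gives
$$m_n:=\frac1{\sqrt\pi}\Big(\log r_n-\frac34\log\log r_n\Big).$$

**Theorem 1.1.** *The sequences $\big(R^+(n)-r_n-m_n\big)_{n\ge10}$ and $\big(r_n-R^-(n)-m_n\big)_{n\ge10}$ are tight. Moreover there is a constant $C$ such that, for every $b\ge1$,*
$$\limsup_{n\to\infty}\mathbf P\big(\max\{R^+(n)-r_n,\ r_n-R^-(n)\}\ge m_n+b\big)\le C\,b\,e^{-2\sqrt\pi\,b}. \tag{1.2}$$

**Remark.** In particular $R^+(n)-R^-(n)-\frac1{\sqrt\pi}\big(\log n-\frac32\log\log n\big)$ is tight. Here $1/\sqrt\pi\approx0.564$. The simulations of [8] gave a fitted coefficient close to $0.53$, which is consistent with a negative second term.

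**Remark.** The bound (1.2) has the same form as the Gaussian tail in [17]. We expect the two sequences to converge in law to randomly shifted Gumbel variables, but we do not prove this.

### 1.2 Strategy of proof

We first fix some notation. Let $n$ be large, and write $r:=r_n$ and $T:=\log r$. By Theorem A, the event
$$\mathcal G:=\big\{B(0,r_t-T^2)\subset A(t)\subset B(0,r_t+T^2)\text{ for all }n/4\le t\le2n\big\}$$
has probability tending to one. Let $t_*:=2n\wedge\min\{t:|X_t|\ge2r\}$. Then $A(t_*)\subset\mathbb B:=B(0,2r+1)$, and $t_*=2n$ on $\mathcal G$.

A *pole* is a site $z$ with $||z|-r|\le r/10$. It is *central* if $||z|-r|\le T^3$. Let $\mathfrak a$ be the potential kernel of simple random walk. For a pole $z=(z_1,z_2)$ put
$$H_z(x):=\frac14\sum_{j=1}^2\frac{z_j}{|z|}\big[\mathfrak a(z-x+e_j)-\mathfrak a(z-x-e_j)\big],\qquad \delta_z:=H_z-H_z(0).$$
This function is discrete harmonic except at the four neighbours of $z$. Define
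$$M_z(t):=\sum_{x\in A(t)}\delta_z(x),\qquad V_z(t):=\sum_{x\in A(t)}\delta_z(x)^2,$$
$$d_z(t):=\operatorname{dist}(z,A(t)),\qquad \sigma_z(\ell):=t_*\wedge\min\{t\ge1:d_z(t)\le\ell\}.$$
For $\ell\ge2$, the process $M_z$ stopped at $\sigma_z(\ell)$ is a martingale. Martingales of this kind were introduced in [11]. The quantity $r_t+M_z(t)$ should be read as the radius of the cluster near $z$. For $t\ge n/4$ we set
$$\rho_z(t):=\max_{n/4\le t'\le t}\big(r_{t'}+M_z(t')\big).$$

We shall need changes of measure. Two absolute constants $\Lambda$ and $\ell_*$ are fixed in Section 2.3. A *tilt* is a probability measure $\mathbf Q=W_{2n}\cdot\mathbf P$, where
$$W_t:=\prod_{i\le t}\big(1+\lambda_i\,\delta_\xi(X_i)\big).$$
Here $\xi$ is a pole, $(\lambda_i)$ is predictable, $|\lambda_i|\le\Lambda$, and $\lambda_i=0$ for $i>\sigma_\xi(\ell_*)$. The choice of $\ell_*$ makes every factor lie in $[1/2,3/2]$, so $W$ is a positive martingale. The measure $\mathbf P$ is itself a tilt.

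Finally, let $K$ be an absolute constant, chosen in Section 4. Given a central pole $\zeta$ and $y\ge1$, put $\omega(x):=y+|x-\zeta|^{1/5}$. We call a time $t\ge n/4$ *$y$-flat at $\zeta$* if, for all sites $x$,
$$x\notin A(t)\ \Longrightarrow\ |x|\ge\rho_\zeta(t)-2\omega(x), \tag{1.3}$$
$$x\in A(t)\ \Longrightarrow\ |x|\le\rho_\zeta(t)+K\omega(x). \tag{1.4}$$
Let $\mathcal R(\zeta,y)$ be the event that all times $t\in[n/4,\sigma_\zeta(y)]$ are $y$-flat at $\zeta$. The proof of Theorem 1.1 rests on the next proposition.

**Proposition 1.2.** *There are constants $K,y_0,c,C$ such that the following holds for large $n$. For every central pole $\zeta$, every $y\in[y_0,T^3]$ and every tilt $\mathbf Q$,*
$$\mathbf Q\big(\mathcal G\setminus\mathcal R(\zeta,y)\big)\le Ce^{-cy^{4/3}}.$$
*Moreover $\mathcal G\subset\mathcal R(\zeta,y)$ when $y\ge T^{11/5}$.*

The bound does not depend on $n$, decays faster than any exponential, and holds under every tilt. All three features are used.

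**Part I: from Proposition 1.2 to Theorem 1.1.** At flat times, $V_\zeta=\frac1{2\pi}\log(r/d_\zeta)+O(1)$. The processes $M_\zeta$ therefore behave like the branches of a branching Brownian motion. We estimate barrier events for $M_\zeta$ with a solution of the backward heat equation. That solution is dominated by the density of a tilt, so Proposition 1.2 can be applied inside a barrier event at no extra cost.

For the upper bound we decompose according to the time and the depth of the worst excursion above a straight line, as in [1] and [17, Section 4].

For the lower bound we sum the barrier functions over a circle of poles. The Poisson kernel has bounded mass on this circle, so the bracket of the resulting martingale is controlled by one-point quantities. No two-point estimate is needed. Bracket computations of a similar kind are used for critical chaos in [14]. Discarding the first scales to obtain concentration is an idea from [13].

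**Part II: proof of Proposition 1.2.** We localize the argument of [11], which plays early points, late points and thin tentacles against each other.

*Step 1.* A deep hole at $z$ forces a martingale with pole at $z$ to be much smaller than $M_\zeta$. The difference of the two has bracket polylogarithmic in $|z-\zeta|$, whatever the value of $n$. This gives (1.3).

*Step 2.* The cluster has no thin tentacles, under any tilt.

*Step 3.* The first site violating (1.4) is then the tip of a thick bump. This bump makes a neighbouring martingale much larger than $M_\zeta$, which is again unlikely.

Section 2 collects the preliminary estimates. Section 3 deduces Theorem 1.1 from Proposition 1.2, which is proved in Section 4. Two lemmas are proved in the appendices.

## 2 Preliminaries

**Convention.** The letters $c,C$ and the symbols $O(\cdot)$, $\asymp$ refer to absolute constants, which may change from line to line. The constant $y_0$ is taken as large as needed. All statements hold for $n$ large enough.

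### 2.1 The Poisson kernel

Recall from [9] that $\Delta\mathfrak a=\mathbf 1_{\{0\}}$, where $\Delta$ is the generator of the walk, and that
$$\mathfrak a(x)=\frac2\pi\log|x|+k_0+\mathfrak e(x),\qquad \mathfrak e(x)=-\frac{\operatorname{Re}(x^4)}{6\pi|x|^6}+O(|x|^{-4}). \tag{2.1}$$
In particular $|\mathfrak e(x)-\mathfrak e(x')|\le C|x|^{-3}$ for neighbours $x,x'$. For a pole $z$, put $p_z(z):=0$ and otherwise
$$p_z(x):=\frac{|z|^2-|x|^2}{2\pi|z|\,|z-x|^2}=\frac1\pi\operatorname{Re}\frac{z/|z|}{z-x}-\frac1{2\pi|z|}.$$
Let $D_z(t)$ be the sum of $|p_z|$ over the symmetric difference of $A(t)$ and $\{x:|x|<|z|\}$.

For $x\in\mathbb B$, $a\ge0$ and $h,\varrho\ge1$ we have
$$|p_z(x)|\le C\,\frac{||x|-|z||}{|x-z|^2},\qquad \#\{x\in B(z,\varrho):||x|-a|\le h\}\le Ch\varrho. \tag{2.2}$$
Whenever we invoke (2.2) to bound a sum, we apply it on each dyadic annulus around the pole.

**Lemma 2.1.** *Let $z,z'$ be poles and $x\in\mathbb B$.*

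*(i) We have $\delta_z(x)=p_z(x)-\frac1{2\pi|z|}+O\big((1+|x-z|)^{-3}\big)$ and $|\delta_z(x)|\le C/(1+|x-z|)$. If $|x-z|\ge2|z-z'|>0$, then $|\delta_z(x)-\delta_{z'}(x)|\le C|z-z'|/|x-z|^2$.*

*(ii) The sum of $|p_z|$ over $\{x\in\mathbb B:a\le|x|<a+1\}$ is at most $C$. For $0\le a\le|z|$ and $1\le d\le2r$,*
$$\sum_{|x|<a}p_z(x)=\frac{a^2}{2|z|}+O(1),\qquad \sum_{|x|<|z|,\ |x-z|\ge d}p_z(x)^2=\frac1{2\pi}\log\frac rd+O(1).$$

*(iii) For $t\le t_*$,*
$$r_t+M_z(t)=|z|-\frac{(|z|-r_t)^2}{2|z|}-D_z(t)+O(1). \tag{2.3}$$
*In particular $r_t+M_z(t)\le|z|+C$.*

*Proof.* (i) The first claim follows from (2.1), because the differences defining $H_z$ are centered. The other two follow by estimating $p_z(x)$ and its gradient in $z$.

(ii) The first claim follows from (2.2). The mean of $p_z$ on each circle $|x|=a<|z|$ is $1/(2\pi|z|)$. In polar coordinates $(\varrho,\phi)$ around $z$ we have $p_z=\frac{\cos\phi}{\pi\varrho}-\frac1{2\pi|z|}$. These two facts give the values of the corresponding integrals. To pass from integrals to sums, use the midpoint rule on unit squares. Interior squares contribute errors $O(|x-z|^{-3})$, and boundary squares contribute $O(1)$ in total by (2.2).

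(iii) The kernel $p_z$ is positive inside the circle through $z$ and negative outside it. Hence $D_z(t)=\sum_{|x|<|z|}p_z-\sum_{A(t)}p_z$. By (i) and (ii) this equals $\frac{|z|^2-r_t^2}{2|z|}-M_z(t)+O(1)$. $\square$

**Lemma 2.2.** *Let $\zeta$ be central, $y\in[y_0,T^3]$, and let $t\in[n/4,\sigma_\zeta(y)]$ be $y$-flat at $\zeta$. With $d:=d_\zeta(t)$,*
$$\rho_\zeta(t)\ge|\zeta|-d-K(y+d^{1/5}),\qquad D_\zeta(t)\le Cd,\qquad V_\zeta(t)=\frac1{2\pi}\log\frac rd+O(1).$$
*On $\mathcal G$ we also have $|r_t+M_\zeta(t)-|\zeta||\le Cd$, and the estimate on $V_\zeta(t)$ extends to all $1\le t<n/4$.*

*Proof.* Note that $d\ge y-1$. The first bound is (1.4) for the occupied site nearest to $\zeta$. Since also $\rho_\zeta(t)\le|\zeta|+C$, the sets $A(t)$ and $\{|x|<|\zeta|,\ |x-\zeta|\ge d\}$ differ only within
$$\big\{x:\ |x-\zeta|\ge d,\ ||x|-|\zeta||\le C(d+|x-\zeta|^{1/5})\big\}.$$
By (2.2), on this set $\sum|p_\zeta|\le Cd$ and $\sum p_\zeta^2\le C$. We also have $\sum_{B(\zeta,d)}|p_\zeta|\le Cd$, and $V_\zeta(t)=\sum_{A(t)}p_\zeta^2+O(1)$ by Lemma 2.1(i). The bounds on $D_\zeta$ and $V_\zeta$ follow.

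On $\mathcal G$ we have $||\zeta|-r_t|\le d+T^2$, so (2.3) gives the next claim. For $t<n/4$, on $\mathcal G$, we have $d_\zeta(t)\asymp r$ and $V_\zeta(t)=O(1)$. $\square$

### 2.2 Deviations under a tilt

**Lemma 2.3.** *Let $\eta:\mathbb Z^2\to\mathbb R$ satisfy $\eta(0)=0$, and let $\Omega\subset\mathbb B$. Let $\tau\le t_*$ be a stopping time such that, for $t\le\tau$, the function $\eta$ is superharmonic on $A(t-1)$ and $X_t\in\Omega$. Put*
$$\mathsf v:=\sum_{x\in\Omega}\eta(x)^2,\qquad \mathsf v':=\max_\xi\sum_{x\in\Omega}\frac{|\eta(x)|}{1+|x-\xi|}.$$
*If $\kappa>0$ and $\kappa\max_\Omega|\eta|\le1/4$, then for every tilt $\mathbf Q$ and every $a>0$,*
$$\mathbf Q\Big(\max_{t\le\tau}\sum_{x\in A(t)}\eta(x)\ge a\Big)\le\exp\big(-\kappa a+C\kappa\mathsf v'+4\kappa^2\mathsf v\big).$$

*Proof.* Write $\varphi_t:=1+\lambda_t\delta_\xi(X_t)$. On $\{t\le\tau\}$,
$$\mathbf E_{\mathbf Q}[\eta(X_t)/\varphi_t\mid\mathcal F_{t-1}]=\mathbf E[\eta(X_t)\mid\mathcal F_{t-1}]\le0.$$
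Hence $\prod_{i\le t\wedge\tau}(1+\kappa\eta(X_i)/\varphi_i)$ is a positive $\mathbf Q$-supermartingale. The logarithm of its $i$-th factor is at least
$$\kappa\eta(X_i)-\frac{C\kappa|\eta(X_i)|}{1+|X_i-\xi|}-4\kappa^2\eta(X_i)^2.$$
The sites $X_i$ are distinct, so the last two terms sum to at least $-C\kappa\mathsf v'-4\kappa^2\mathsf v$. The maximal inequality concludes the proof. $\square$

We record a consequence of summing over dyadic annuli:
$$\begin{gathered}\text{if }|\eta(x)|\le\frac{\gamma\,d}{|x-\zeta|^2}\text{ on }\{|x-\zeta|\ge d\},\text{ where }d\ge1,\\ \text{then this region contributes at most }C\gamma^2\text{ to }\mathsf v\text{ and }C\gamma\text{ to }\mathsf v'.\end{gathered} \tag{2.4}$$

### 2.3 Barrier functions

Let $g(u):=\sinh u/\cosh^2u$ and let $(\beta_v)$ be a standard Brownian motion. For $a\in\{1,\frac14\}$ and $v\ge0$ set $f_a(v,u):=\mathbf E\,g(a(u+\beta_v))$. The next lemma is proved in Appendix A.

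**Lemma 2.4.** *The function $f_a$ is odd in $u$, is positive for $u>0$, and solves $\partial_vf_a=\frac12\partial_u^2f_a$. Moreover:*

*(i) $f_1(v,u)\le Cf_{1/4}(v,u)\le C^2u(1+v)^{-3/2}$ for $u\ge0$, and $f_1(v,1)\ge c(1+v)^{-3/2}$;*

*(ii) $f_a(v,u)\asymp e^{-au}$ for $u\ge1$ and $v\le2$;*

*(iii) $|\partial_u^kf_a(v',u')|\le Cf_a(v,u)$ for $0\le k\le4$, $u\ge1$, $|u'-u|\le2$ and $|v'-v|\le1$.*

From now on
$$S:=\frac T{2\pi},\qquad m:=m_n,\qquad \alpha:=\frac mS=2\sqrt\pi\Big(1-\frac{3\log T}{4T}\Big)\in[3,3.6].$$
For a horizon $h$ and an offset $b$, define
$$F_{h,b}(v,x):=e^{\alpha x-\alpha^2v/2}\,f_{1/4}(h-v,\ \alpha v+b-x).$$
This function solves $\partial_vF+\frac12\partial_x^2F=0$. Suppose that $\alpha v+b-x\ge1$ and $v\le h-1$. By Lemma 2.4(iii), $\lambda:=\partial_x\log F_{h,b}(v,x)$ is bounded in absolute value by a constant $\Lambda\ge2$. For $|\delta|\le1/(2\Lambda)$, Taylor's formula gives
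$$F_{h,b}(v+\delta^2,x+\delta)\le F_{h,b}(v,x)\,(1+\lambda\delta)\,(1+C|\delta|^3). \tag{2.5}$$
We fix $\ell_*\ge3$ such that $|\delta_z(x)|\le1/(2\Lambda)$ for all poles $z$ and all $x\in\mathbb B$ with $|x-z|\ge\ell_*-1$.

Let $s\in\{+1,-1\}$. A tilt with pole $\zeta$ is said to *follow* $F_{h,b}$ on a time interval if, on that interval, $\lambda_{t+1}=s\,\partial_x\log F_{h,b}(V_\zeta(t),sM_\zeta(t))$. We have $\sum_{x\in\mathbb B}|\delta_\zeta(x)|^3\le C$. So by (2.5), along such an interval $F_{h,b}(V_\zeta,sM_\zeta)$ is multiplied by at most $C$ times the factor by which $W$ is multiplied.

**Lemma 2.5.** *Let $\zeta$ be a pole, let $b,w_1,w_2\ge1$ and $0\le S_1\le S_2$. Put $u(t):=\alpha V_\zeta(t)+b-sM_\zeta(t)$. Let $\mathcal E$ be the event that there are times $t_1\le t_2\le\sigma_\zeta(\ell_*)$ such that*
$$u\ge1\text{ on }[0,t_2],\qquad u(t_i)\le w_i,\qquad V_\zeta(t_i)\in[S_i,S_i+1]\quad(i=1,2).$$
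*There is a tilt $\mathbf Q$ such that, for every event $\mathcal B$,*
$$\mathbf P(\mathcal E\cap\mathcal B)\le C\,\frac{b\,w_1\,e^{(w_1+w_2)/4}\,e^{-\alpha(b-w_2)-\alpha^2S_2/2}}{(1+S_1)^{3/2}(1+S_2-S_1)^{3/2}}\ \mathbf Q(\mathcal B).$$

*Proof.* Let $t_1$, and then $t_2$, be the first times at which the stated conditions hold. Let the tilt follow $F_{S_1+2,b}$ until $t_1$, and then $F_{S_2+2,b}$ until $t_2$. It is switched off at $t_2$, or as soon as $u<1$ or $V_\zeta$ exceeds the current $S_i+1$. On $\mathcal E$, with $v_i:=V_\zeta(t_i)$ and $f:=f_{1/4}$,
$$CW_{2n}\ge e^{\alpha^2v_2/2+\alpha(b-u(t_2))}\,\frac{f(S_1+2-v_1,u(t_1))}{f(S_1+2,b)}\,\frac{f(S_2+2-v_2,u(t_2))}{f(S_2+2-v_1,u(t_1))}.$$
Bound the numerators by Lemma 2.4(ii) and the denominators by Lemma 2.4(i). Then use $\mathbf P(\mathcal E\cap\mathcal B)=\mathbf E_{\mathbf Q}[W_{2n}^{-1};\mathcal E\cap\mathcal B]$. $\square$

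With $t_1=t_2$, $S_1=S_2$ and $w_1=w_2$, we call this the *one-step* bound.

## 3 Proof of Theorem 1.1 assuming Proposition 1.2

Fix $s\in\{+1,-1\}$. The sign $+$ corresponds to the outradius and the sign $-$ to the inradius. By the definition of $\alpha$ and the concavity of the logarithm,
$$e^{-\alpha^2S/2}\le\frac{T^{3/2}}r,\qquad e^{\,j-\alpha^2j/(4\pi)}\le T^{3j/(2T)}\le(1+j)^{3/2}\quad(0\le j\le T). \tag{3.1}$$

### 3.1 The upper bound

Let $b\ge1$ and $R:=r+s(m+b)$. Let $E(b)$ be the event that some site $x$ with $||x|-R|\le1$ is occupied (if $s=+$) or vacant (if $s=-$) at time $n$. We shall prove that
$$\mathbf P(E(b)\cap\mathcal G)\le Cbe^{-\alpha b}. \tag{3.2}$$
The cluster is connected, so for $s=+$ we have $\{R^+(n)\ge r+m+b\}\subset E(b)$. For $s=-$ we have $\{R^-(n)\le r-m-b\}\subset\bigcup_{i\ge0}E(b+i)$. Thus (3.2) implies (1.2). By the definition of $\mathcal G$ we may assume $b\le T^2$.

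Put $C_1:=2K+4$ and $\ell_j:=re^{-j}$. For a pole $\zeta$, set
$$u_\zeta(t):=\alpha V_\zeta(t)+b-sM_\zeta(t),\qquad j_\zeta(t):=\max\big\{0,\lfloor\log(r/d_\zeta(t))\rfloor\big\}.$$
For integers $k\ge1$ and $j\ge0$ with $\ell_j\ge y_0-1$, let $\mathcal A(j,k)$ be the following event. There are a central pole $\zeta$ with $||\zeta|-R|\le2C_1\ell_j$ and a time $t\le t_*$ such that
$$j_\zeta(t)=j,\qquad u_\zeta\ge-k-1\text{ on }[0,t],\qquad u_\zeta(t)\le-k.$$
The proof of the next lemma is given in Section 3.3.

**Lemma 3.1.** *We have $\mathbf P(\mathcal A(j,k)\cap\mathcal G)\le C(b+k)e^{-\alpha(b+k)}$.*

Let $\mathcal A$ be the union of the events $\mathcal A(j,k)$ with $\min(j,T-j)\le e^k$. Since $\alpha\ge3$, Lemma 3.1 gives $\mathbf P(\mathcal A\cap\mathcal G)\le Cbe^{-\alpha b}$.

Fix a site $x$ with $||x|-R|\le1$. Let $E_x$ be the event that $x$ is occupied (if $s=+$) or vacant (if $s=-$) at time $n$. There are at most $Cr$ such sites, so it remains to show that
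$$\mathbf P\big((E_x\cap\mathcal G)\setminus\mathcal A\big)\le Cr^{-1}be^{-\alpha b}. \tag{3.3}$$

We may take $y_0$ to be an integer. For each integer $y\ge y_0$ choose a pole $\zeta_y$ as follows. If $s=+$, let $\zeta_y:=x$. If $s=-$, let $\zeta_y$ be a site nearest to $x+C_1y\,x/|x|$. Let $\Upsilon$ be the least $y\ge y_0$ for which $\mathcal R(\zeta_y,y)$ holds. By Proposition 1.2, $\Upsilon\le T^{11/5}+1$ on $\mathcal G$, so the poles involved are central. Moreover, for every tilt,
$$\mathbf Q(\Upsilon=y,\ \mathcal G)\le Ce^{-cy^{4/3}}. \tag{3.4}$$

We now work on $E_x\cap\mathcal G\cap\{\Upsilon=y\}$, and write $\zeta:=\zeta_y$ and $t_2:=\sigma_\zeta(y)$. Then $n/4\le t_2<t_*$ and $y-1\le d_\zeta(t_2)\le y$.

If $s=+$, clearly $t_2\le n$. If $s=-$, Lemma 2.2 gives $\rho_\zeta(t_2)\ge|\zeta|-(2K+1)y$. By (1.3) and the choice of $C_1$, the site $x$ is then occupied at time $t_2$, so $t_2>n$. In both cases Lemma 2.2 yields $sM_\zeta(t_2)\ge m+b-Cy$ and $|V_\zeta(t_2)-S|\le Cy$. Therefore $u_\zeta(t_2)\le Cy$.

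Let $k\ge0$ be the least integer such that $u_\zeta\ge-k-1$ on $[0,t_2]$.

*Case $k=0$.* Apply the one-step bound with offset $b+2$ and $w_2=Cy$, and take $\mathcal B:=\{\Upsilon=y\}\cap\mathcal G$. Sum over the integers $S_2$ with $|S_2-S|\le Cy$. By (3.1) and (3.4), this case has probability at most
$$Cr^{-1}be^{-\alpha b}\,e^{Cy-cy^{4/3}}. \tag{3.5}$$

*Case $k\ge1$.* There is a time $t_1\le t_2$ with $u_\zeta(t_1)<-k$. Let $j:=j_\zeta(t_1)$. Then $\ell_j\ge y-1$, and so $||\zeta|-R|\le2C_1\ell_j$. Outside $\mathcal A$ we must therefore have $\min(j,T-j)>e^k$. By Lemma 2.2, $V_\zeta(t_1)=j/(2\pi)+O(1)$. Hence the integer parts $S_1,S_2$ of $V_\zeta(t_1),V_\zeta(t_2)$ satisfy
$$|S_2-S|\le Cy,\qquad \min(S_1,S_2-S_1)\ge\frac{e^k}{2\pi}-Cy.$$
The sum of $(1+S_1)^{-3/2}(1+S_2-S_1)^{-3/2}$ over these pairs is at most $Cy^CT^{-3/2}e^{-k/2}$. Apply Lemma 2.5 with offset $b+k+2$, $w_1=2$ and $w_2=k+Cy$. This case has probability at most
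$$Cr^{-1}(b+k)e^{-\alpha b}\,e^{k/4-k/2}\,e^{Cy-cy^{4/3}}. \tag{3.6}$$

Summing (3.5) and (3.6) over $k$ and $y$ gives (3.3). $\square$

### 3.2 The lower bound

Fix $\epsilon\in(0,1/2)$, $y\ge y_0$ and $U\ge1$. A constant $b=b(\epsilon,y,U)$ is chosen at the end, and no estimate depends on it once $n$ is large. Define
$$\Gamma:=\big\{\zeta:\ \big||\zeta|-r-s(m-b)\big|\le1\big\},\qquad t_0:=\lceil(1-\epsilon)^2n\rceil,\qquad S_0:=\frac1{2\pi}\log\frac{\epsilon r}{C_2y},$$
where $C_2$ is a large absolute constant. We have $\#\Gamma\asymp r$.

Call $\zeta\in\Gamma$ *fresh* if $t_0<t_*$, $d_\zeta(t_0)\in[\epsilon r/2,2\epsilon r]$, the time $t_0$ is $y$-flat at $\zeta$, and $|M_\zeta(t_0)|\le U$. Apply Lemma 2.3 with $\eta=\pm\delta_\zeta$, $\kappa=1$ and $\tau=\sigma_\zeta(\epsilon r/2)$. Together with Proposition 1.2, this gives
$$\mathbf P(\zeta\text{ is not fresh},\ \mathcal G)\le Ce^{-cy^{4/3}}+C\epsilon^{-C}e^{-U}. \tag{3.7}$$

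For a fresh pole $\zeta$ and $t\ge t_0$, put
$$v_t:=V_\zeta(t)-V_\zeta(t_0),\qquad x_t:=s\big(M_\zeta(t)-M_\zeta(t_0)\big),\qquad u_t:=\alpha v_t+1-x_t.$$
Let $\theta=\theta_\zeta$ be the first time $t>t_0$ at which $u_t\le0$, or $v_t\ge S_0$, or $t=t_*$, or $t$ is not $y$-flat at $\zeta$. By Lemma 2.2 and induction on $t$, if $C_2$ is large enough then $\theta\le\sigma_\zeta(y)$ and
$$d_\zeta(t)\asymp\epsilon r\,e^{-2\pi v_t}\qquad(t_0\le t<\theta). \tag{3.8}$$
Call a fresh pole *successful* if $\theta$ is $y$-flat at $\zeta$, $v_\theta\ge S_0$ and $u_\theta\le U$. We claim that
$$\mathbf P(\text{no pole is successful},\ \mathcal G)\le C\big(\sqrt\epsilon+y^{-1}+e^{-cy^{4/3}}+\epsilon^{-C}e^{-U}+e^{-U/2}\big). \tag{3.9}$$

**The lower bound follows from (3.9).** Choose $\epsilon$ small, and then $y$ and $U$ large, so that the right side of (3.9) is as small as we wish. Suppose that $\mathcal G$ holds and that $\zeta$ is successful. Then
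$$sM_\zeta(\theta)\ge\alpha S_0-2U\ge m-b_1,$$
where $b_1$ depends only on $\epsilon,y,U$. By Lemma 2.2, $d_\zeta(\theta)\le Cy$ and $|r_\theta+M_\zeta(\theta)-|\zeta||\le Cy$. Hence
$$s(r_\theta-r)\le b_1-b+Cy+1.$$
Choose $b$ so that the right side is negative. If $s=+$, then $\theta\le n$, and so $R^+(n)\ge|\zeta|-Cy\ge r+m-b-Cy-1$. If $s=-$, then $\theta\ge n$. Since $\zeta\notin A(\theta)$, we get $R^-(n)\le|\zeta|\le r-m+b+1$. Together with (1.2), this proves Theorem 1.1.

**Proof of (3.9).** Define
$$\Phi(v,x):=e^{\alpha x-\alpha^2v/2}f_1(S_0+1-v,\ \alpha v+1-x),\qquad Y_\zeta:=\Phi(v_\theta,x_\theta).$$
We have $\Phi(0,0)\asymp T^{-3/2}$. Write $F_t:=F_{S_0+1,2}(v_t,x_t)$. Let $\mathbf Q_\zeta$, with density process $W$, be the tilt that follows this function from $t_0$ to $\theta$ when $\zeta$ is fresh, and is switched off otherwise. Then
$$F_t\le CT^{-3/2}W_t\qquad(t_0\le t\le\theta). \tag{3.10}$$

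The function $\Phi$ solves the backward heat equation. By Lemma 2.4, during the step from $t-1$ to $t\le\theta$, both $|\Phi|$ and its first four $x$-derivatives are bounded by $CF_{t-1}$. Taylor's formula therefore gives $Y_\zeta=\Phi(0,0)+N_\zeta+\mathrm{Err}_\zeta$, where
$$N_\zeta:=s\sum_{t_0<t\le\theta}\partial_x\Phi(v_{t-1},x_{t-1})\,\delta_\zeta(X_t),\qquad |\mathrm{Err}_\zeta|\le C\sum_{t_0<t\le\theta}F_{t-1}|\delta_\zeta(X_t)|^3.$$
All these variables are set to $0$ when $\zeta$ is not fresh. Put $N:=\sum_\zeta N_\zeta$. We show below that
$$\mathbf E N^2\le C\epsilon\,r^2T^{-3}. \tag{3.11}$$

We have $W_{t-1}\le2W_t$, and the sites $X_t$, $t\le\theta$, lie at distance at least $y-1$ from $\zeta$. So (3.10) gives
$$\mathbf E|\mathrm{Err}_\zeta|\le CT^{-3/2}\,\mathbf E_{\mathbf Q_\zeta}\sum_{t\le\theta}|\delta_\zeta(X_t)|^3\le CT^{-3/2}y^{-1}.$$

On $\mathcal G$ we have $\theta<t_*$. A fresh pole that is not successful then falls into one of three cases.

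- If $u_\theta\le0$, then $Y_\zeta\le0$.
- If $\theta$ is not flat, then $\mathcal R(\zeta,y)$ fails. Since $|Y_\zeta|\le CT^{-3/2}W_\theta$, this case contributes to $\mathbf E[Y_\zeta^+;\mathcal G]$ at most $CT^{-3/2}\mathbf Q_\zeta(\mathcal G\setminus\mathcal R(\zeta,y))\le CT^{-3/2}e^{-cy^{4/3}}$.
- If $v_\theta\ge S_0$ and $u_\theta>U$, then $Y_\zeta\le Ce^{-3U/4}F_\theta$ by Lemma 2.4(ii). This case contributes at most $CT^{-3/2}e^{-3U/4}$.

If no pole is successful, then
$$\#\Gamma\cdot\Phi(0,0)\le\#\{\zeta\text{ not fresh}\}\,\Phi(0,0)+|N|+\sum_\zeta|\mathrm{Err}_\zeta|+\sum_{\zeta\text{ not successful}}Y_\zeta^+ .$$
Markov's inequality, (3.7) and (3.11) now give (3.9).

**Proof of (3.11).** By Lemma 2.1(i) and (2.2), $\sum_{\zeta\in\Gamma}|\delta_\zeta(x)|\le C$ for every $x\in\mathbb B$. The variable $N$ is a sum of martingale differences. Applying the Cauchy–Schwarz inequality to each of them gives
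$$\mathbf EN^2\le C\sum_{\zeta\in\Gamma}\mathbf E\sum_{t_0<t\le\theta}F_{t-1}^2\,|\delta_\zeta(X_t)|.$$
Put $P_\zeta:=\delta_\zeta+\frac1{2\pi|\zeta|}$. On $\{t\le\theta\}$ the conditional mean of $P_\zeta(X_t)$ given $\mathcal F_{t-1}$ is $\frac1{2\pi|\zeta|}$. We may therefore replace $|\delta_\zeta(X_t)|$ by $2|P_\zeta(X_t)|$ in the last display.

Fix $\zeta$ and an integer $0\le j\le S_0$. Let $I_j$ be the set of times $t\in(t_0,\theta]$ with $v_{t-1}\in[j,j+1)$. For $t\le t'$, the sum of $|p_\zeta|$ over $A(t')\setminus A(t)$ is at most $D_\zeta(t)+D_\zeta(t')$. So Lemmas 2.1 and 2.2 and (3.8) give
$$\sum_{t\in I_j}|P_\zeta(X_t)|\le C\epsilon r\,e^{-2\pi j}. \tag{3.12}$$
For $t\in I_j$, write $\tilde u:=u_{t-1}+1\ge1$. Use Lemma 2.4(i), (ii) and the bound $\tilde u^2e^{-\alpha\tilde u}\le Ce^{-\tilde u/4}$ to get
$$F_{t-1}^2\le C\,\frac{e^{\alpha^2j/2}}{(1+S_0-j)^3}\,F_{j+2,2}(v_{t-1},x_{t-1}).$$
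Let $W^{(j)}$ be the density of the tilt that follows $F_{j+2,2}$ from $t_0$ until $v_t\ge j+1$ or $t=\theta$. The last factor above is at most $C(1+j)^{-3/2}W^{(j)}_t$. Taking expectations and using (3.12), we obtain
$$\mathbf EN^2\le C\epsilon r^2\sum_{j\le S_0}\frac{e^{(\alpha^2/2-2\pi)j}}{(1+j)^{3/2}(1+S_0-j)^3}.$$
The terms with $j\le S_0/2$ sum to at most $CT^{-3}$. For the others, use $S-S_0=O_{\epsilon,y}(1)$ and concavity as in (3.1):
$$e^{(\alpha^2/2-2\pi)j}\le CT^{-3j/(2S)}\le CT^{-3/2}(1+S_0-j)^{3/2}.$$
These terms also sum to at most $CT^{-3}$, and (3.11) follows. $\square$

### 3.3 Proof of Lemma 3.1

Write $\ell:=\ell_j$. The poles allowed in $\mathcal A(j,k)$ are covered by at most $Ce^j$ balls $B(\zeta_0,\ell/100)$ with $\zeta_0$ central. Fix one of these balls, put $\tau:=\sigma_{\zeta_0}(\ell/3)$, and define
$$\mathrm{Osc}:=\max_{\zeta\in B(\zeta_0,\ell/100)}\ \max_{t\le\tau}|M_\zeta(t)-M_{\zeta_0}(t)|.$$
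By Lemma 2.1(i), $|V_\zeta-V_{\zeta_0}|\le C$ up to time $\tau$ for every $\zeta$ in the ball.

We bound $\mathrm{Osc}$ by chaining. Take $\ell2^{-i}$-nets of the ball for $i\ge0$, the first one being $\{\zeta_0\}$. Consecutive nets are joined by at most $C4^i$ links $(z,z')$ of length at most $\ell2^{-i}$. For $\eta=\pm(\delta_z-\delta_{z'})$, Lemma 2.1(i) and (2.4) give
$$\mathsf v\le C4^{-i},\qquad \mathsf v'\le C2^{-i},\qquad \max_\Omega|\eta|\le C2^{-i}/\ell.$$
Apply Lemma 2.3 with $\kappa=24\cdot2^i$ and $a=y2^{-i/2}/4$, which is allowed because $\ell\ge y_0-1$. For every tilt and every $y\ge1$,
$$\mathbf Q(\mathrm{Osc}>y)\le C\sum_{i\ge0}4^ie^{-6y2^{i/2}}\le Ce^{-6y}.$$

Let $\Upsilon_0$ be the least integer $y\ge y_0$ for which $\mathcal R(\zeta_0,y)$ holds. Put $\mathcal B_y:=\mathcal G\cap\{\lceil\max(\Upsilon_0,\mathrm{Osc})\rceil=y\}$. With Proposition 1.2, we have $\mathbf Q(\mathcal B_y)\le Ce^{-6y}$ for every tilt.

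Suppose that $\mathcal B_y$ holds and that $\mathcal A(j,k)$ is realized by a pole of our ball at time $t$. Then $\ell/3<d_{\zeta_0}(t)\le2\ell$, so $t\le\tau$. It follows that
$$u_{\zeta_0}\ge-k-y-C\text{ on }[0,t],\qquad u_{\zeta_0}(t)\le-k+y+C.$$
Apply Lemma 2.2 at time $t\wedge\sigma_{\zeta_0}(\Upsilon_0)$. Since $V_{\zeta_0}$ is nondecreasing, we get $V_{\zeta_0}(t)\ge j/(2\pi)-C\log y$.

Now use the one-step bound with offset $b+k+y+C$ and $w_2=2y+C$, and sum over the possible integer parts of $V_{\zeta_0}(t)$. The probability of the event under consideration is at most
$$C(b+k)e^{-\alpha(b+k)}\,\frac{e^{-\alpha^2j/(4\pi)}}{(1+j)^{3/2}}\ y^Ce^{(\alpha+1)y}e^{-6y}.$$
Since $\alpha+1<5$, this is summable in $y$. Summing over the $Ce^j$ balls and using (3.1) proves the lemma. $\square$

## 4 Flatness of the cluster near a pole

In this section we prove Proposition 1.2, without using Lemma 2.2 or Section 3. Fix a central pole $\zeta$, a number $y\in[y_0,T^3]$ and a tilt $\mathbf Q$. Put $L:=\sqrt y$.

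We need three lemmas. The first is a version, valid under tilts, of the thin tentacle lemma of [11]. It is proved in Appendix B. The other two are proved in Section 4.1.

**Lemma 4.1.** *There is a constant $b_0>0$ such that, for every site $z$ and every integer $1\le\varrho<|z|$,*
$$\mathbf Q\big(\exists t:\ X_t=z,\ \#(A(t)\cap B(z,\varrho))\le b_0\varrho^2\big)\le Ce^{-c\varrho^{4/3}}.$$

**Lemma 4.2.** *For every pole $z$,*
$$\mathbf Q\big(\exists t\le\sigma_\zeta(y):\ z\notin A(t),\ |z|<r_t+M_\zeta(t)-2\omega(z)\big)\le e^{-y^{1/3}\omega(z)/2}.$$

**Lemma 4.3.** *For every pole $z$,*
$$\mathbf Q\big(\exists t\le\sigma_\zeta(y)\wedge\sigma_z(L):\ M_z(t)-M_\zeta(t)\ge\omega(z)\big)\le e^{-y^{1/3}\omega(z)/2}.$$

*Proof of Proposition 1.2.* We work on $\mathcal G$ and consider times $t\in[n/4,\sigma_\zeta(y)]$.

Since $\zeta\notin A(t)$, we have $r_t\le|\zeta|+T^2$. The cluster differs from the disc of radius $\min(r_t,|\zeta|)$ only inside an annulus of width $3T^2$. Lemma 2.1 then gives $|M_\zeta(t)|\le CT^2$, and so $\rho_\zeta(t)=r_t+O(T^2)$. Consequently (1.3) and (1.4) hold at every site $x$ with $\omega(x)\ge T^{11/5}$. This proves the last assertion of the proposition. It also shows that any violation occurs within distance $T^{11}$ of $\zeta$, and so at a pole.

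Discard the events of Lemmas 4.2 and 4.3 for all poles $z$. Discard also the events of Lemma 4.1 for all poles $z$ and all $\varrho\ge\omega(z)$. Since $\omega(z)=y+|z-\zeta|^{1/5}$, the discarded events have total probability at most $Ce^{-cy^{4/3}}$. A site that is vacant at time $t$ was vacant at all earlier times, so (1.3) now holds for all our $t$.

Suppose that (1.4) fails, and let $t$ be the first time at which it does. At time $\lceil n/4\rceil$ no pole is occupied, so $t>\lceil n/4\rceil$. As $\rho_\zeta$ is nondecreasing, the offending site is $z:=X_t$. Write
$$\rho:=\rho_\zeta(t),\qquad E:=|z|-\rho>K\omega(z).$$
On $\mathcal G$ we have $E\le CT^2$ and $||z|-r_t|\le CT^2$. Since $\omega(x)\le\omega(z)+|x-z|^{1/5}$, every $x\in A(t)$ satisfies
$$|x|\le|z|+K|x-z|^{1/5}. \tag{4.1}$$
Let $w$ be a site nearest to $z+3Lz/|z|$. If $y_0$ is large in terms of $K$, then (4.1) shows that $d_w(t)>L$. We now estimate $D_w(t)$ from both sides. Until $K$ is chosen, the constants do not depend on it, and we assume $K\ge6$.

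*Lower bound.* By (2.3) and Lemma 4.3,
$$D_w(t)\ge|w|-r_t-M_w(t)-C\ge|w|-\rho-\omega(w)-C\ge E-\omega(z). \tag{4.2}$$

*Upper bound.* Put $a:=\rho-2\omega(z)$. Then $|w|-a=E+2\omega(z)+3L+O(1)$, which lies in $[E,2E]$. Also $|x-z|\le5|x-w|$ whenever $|x-w|\ge L$. The sum $D_w(t)$ has three parts.

1. The occupied sites with $|x|\ge|w|$ satisfy $|x|-|w|\le CK|x-w|^{1/5}$, by (4.1). By (2.2) they contribute at most $CK^2$.

2. The vacant sites with $|x|<a$ satisfy $|x|\ge a-2|x-z|^{1/5}$, by (1.3). They lie at distance at least $E$ from $w$. By (2.2) they contribute at most
$$C\sum_{2^i\ge E/2}2^{i/5}\,2^i\,\frac{E+2^{i/5}}{4^i}\le CE^{1/5}.$$

3. By Lemma 2.1(ii), the vacant sites with $a\le|x|<|w|$ contribute at most
$$|w|-a+C-\Sigma,\qquad\text{where }\Sigma:=\sum_{x\in A(t),\ a\le|x|<|w|}p_w(x).$$

To bound $\Sigma$ from below, take $\varrho:=\lfloor E/2\rfloor\ge\omega(z)$. By Lemma 4.1, the ball $B(z,\varrho)$ contains more than $b_0\varrho^2$ occupied sites, and all of them satisfy $|x|\ge a$. By (4.1) and (2.2), at most $C(\varepsilon\varrho+K\varrho^{1/5})\varrho$ of them satisfy $|x|\ge|z|-\varepsilon\varrho$. This number is at most $b_0\varrho^2/2$ if $\varepsilon$ is a small absolute constant and $y_0$ is large in terms of $K$. At each of the other sites,
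$$p_w(x)\ge\frac{\varepsilon\varrho}{2\pi(2\varrho)^2}.$$
Hence $\Sigma\ge c_1E$, with an absolute constant $c_1>0$. Using $L\le\sqrt E$, we conclude that
$$D_w(t)\le E+2\omega(z)-c_1E+C\sqrt E+CK^2. \tag{4.3}$$

Together, (4.2) and (4.3) give $c_1E\le3\omega(z)+C\sqrt E+CK^2$. Choose $K:=\max(6,6/c_1)$, so that $3\omega(z)\le c_1E/2$. Since $E\ge y_0$, we reach a contradiction when $y_0$ is large. Thus (1.4) holds as well. $\square$

### 4.1 Proof of Lemmas 4.2 and 4.3

Put $d:=|z-\zeta|+L$ and $\kappa:=y^{1/3}$. In both proofs we apply Lemma 2.3 to a function $\eta$ satisfying
$$\max_\Omega|\eta|\le C\,\frac{\log L}L,\qquad \mathsf v+\mathsf v'\le C\log^2d. \tag{4.4}$$
If $y_0$ is large, then $\kappa\max_\Omega|\eta|\le1/4$ and $C\kappa\log^2d\le\omega(z)/2$. With $a=\omega(z)$, Lemma 2.3 then gives the bound $e^{-\kappa\omega(z)/2}$.

*Proof of Lemma 4.3.* Take $\eta:=\delta_z-\delta_\zeta$ and $\tau:=\sigma_\zeta(y)\wedge\sigma_z(L)$. Let $\Omega$ be the set of sites of $\mathbb B$ at distance at least $L-1$ from both poles. For $|x-\zeta|\ge5d$, Lemma 2.1(i) gives $|\eta(x)|\le Cd/|x-\zeta|^2$, and (2.4) applies. On $B(\zeta,5d)$ we have $\sum\eta^2\le C\log d$, and the Cauchy–Schwarz inequality bounds the contribution to $\mathsf v'$. This proves (4.4). $\square$

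*Proof of Lemma 4.2.* The neighbours of a hole may be occupied, so $\delta_z$ cannot be used here. We replace it by a dipole of length $2L$ that is subharmonic away from $z$.

Let $z^*:=z+2Lz/|z|$. Choose a probability measure $\mu$ on $\mathbb Z^2$, supported within distance $3$ of $z^*$, with mean $z^*$ and identity covariance. To build it, take in each coordinate a law on two consecutive integers with the right mean, and add an independent lazy $\pm1$ step. Define
$$h(x):=\frac1{4L}\sum_{x'}\mu(x')\big[\mathfrak a(x-x')-\mathfrak a(x-z)\big]-\frac1{4\pi L}\log\frac{|z^*|}{|z|},$$
$$\hat h(x):=\frac1{2\pi L}\log\frac{|x-z^*|}{|x-z|}-\frac1{4\pi L}\log\frac{|z^*|}{|z|}.$$
The function $h$ is subharmonic off $z$, and $|h|\le C\log L/L$. For $x\in\mathbb B$ with $|x-z|\ge4L$,
$$h(x)=\hat h(x)+O(|x-z|^{-3}),\qquad \hat h(x)=p_z(x)+O(L|x-z|^{-2}). \tag{4.5}$$
The first estimate follows from (2.1) and Taylor's formula. The terms of order one and two vanish because of the choice of $\mu$ and the harmonicity of $\log|\cdot|$. The second estimate is Taylor's formula again.

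The function $\hat h$ is negative outside the disc of radius $\sqrt{|z||z^*|}$ centered at $0$. Inside this disc, $2\pi L\hat h$ is its Green function with pole $z$. Therefore
$$\int\hat h^+=\frac1{2\pi L}\cdot\frac\pi2\big(|z||z^*|-|z|^2\big)=\frac{|z|}2.$$
Compare sum and integral as in Lemma 2.1, and bound $h$ crudely on $B(z,4L)$. This gives $\sum_{\mathbb B}h^+\le|z|/2+CL\log L$. Also $h(0)=\frac1{2\pi|z|}+O(Lr^{-2})$. Hence, for every $t\le t_*$,
$$\sum_{x\in A(t)}\big(h(x)-h(0)\big)\le\frac{|z|^2-r_t^2}{2|z|}+CL\log L\le|z|-r_t+\omega(z). \tag{4.6}$$

Let $\eta:=\delta_\zeta-(h-h(0))$. Let $\tau$ be the minimum of $\sigma_\zeta(y)$ and the time at which $z$ becomes occupied. For $t\le\tau$, the function $\eta$ is superharmonic on $A(t-1)$. Take $\Omega:=\{x\in\mathbb B:|x-\zeta|\ge y-1\}$. The ball $B(z,4L)$ contributes at most $C\log^2L$ to $\mathsf v$. Elsewhere (4.5) lets us argue as in the proof of Lemma 4.3, so (4.4) holds.

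On the event of the lemma, (4.6) shows that $\sum_{x\in A(t)}\eta(x)\ge\omega(z)$ for some $t\le\tau$. Lemma 2.3 concludes the proof. $\square$

## Appendix

## A Proof of Lemma 2.4

Let $\phi_v$ be the centered Gaussian density with variance $v$. For an odd function $G$ and $u\ge0$,
$$\mathbf E\,G(u+\beta_v)=\int_0^\infty q_v(u,u')\,G(u')\,du',\qquad q_v(u,u'):=\phi_v(u-u')-\phi_v(u+u').$$
We have $0\le q_v(u,u')\le Cuu'v^{-3/2}$, and $q_v(1,u')\ge cv^{-3/2}$ for $v\ge1$ and $u'\in[1,2]$. This gives positivity and, for $v\ge1$, the bounds in (i). The first inequality in (i) holds for all $v$, since $g(u)\le Cg(u/4)$ on $(0,\infty)$.

The functions $g''$ and $g''''$ are odd and bounded by $C|g|$. By the positivity of $q_v$,
$$|\partial_u^2f_a|+|\partial_u^4f_a|\le C|f_a|. \tag{A.1}$$
In particular $|\partial_vf_a|\le C|f_a|$, so $f_a(v',u)\asymp f_a(v,u)$ when $u>0$ and $|v-v'|\le2$. Comparing with $v=0$ gives (ii), and also (i) for $v\le1$.

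For (iii), fix $v$ and $u\ge1$, and put $\psi:=f_a(v,\cdot)$. By (A.1) and Gronwall's lemma, $|\psi|+|\psi'|+|\psi''|\le C(\psi(u)+|\psi'(u)|)$ on $[u-3,u+3]$. Since $\psi>0$ on $(0,\infty)$, Taylor's formula at $u$ gives, for $0<t<1$,
$$t|\psi'(u)|\le\psi(u)+Ct^2\big(\psi(u)+|\psi'(u)|\big).$$
Taking $t$ small yields $|\psi'(u)|\le C\psi(u)$. This proves (iii) for $k\le2$. The case $k=4$ follows from (A.1), and the case $k=3$ by interpolation. $\square$

## B Proof of Lemma 4.1

We begin with a crossing estimate. Let $\Omega\subset\mathbb Z^2$ have at most $N$ sites, where $N\ge1$. From any starting point, simple random walk lies in $\Omega$ at time $C_3N$ with probability at most $1/4$, if $C_3$ is large. It moves a distance $C_4\sqrt N$ before that time with probability at most $1/4$, if $C_4$ is large. By iteration, it moves a distance $w$ without leaving $\Omega$ with probability at most $Ce^{-cw/\sqrt N}$.

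Under a tilt, given the past of the process up to any step of the current particle, the rest of its path has density at most $3$ with respect to simple random walk. The same bound, say $q(w,N):=Ce^{-cw/\sqrt N}$, therefore holds under $\mathbf Q$.

Let $\mathcal N(a)$ be the number of occupied sites in $B(z,a)$ at the time when $z$ becomes occupied. We claim that, for $w\ge1$, $3w\le a\le\varrho$ and integers $N,N'\ge1$,
$$\mathbf Q\big(\mathcal N(a)\le N,\ \mathcal N(a-3w)\ge N'\big)\le\binom{N+N'}{N'}\,q(w,N)^{N'}. \tag{B.1}$$
Each particle that enters $B(z,a-w)$ makes one trial, starting from its entrance point. The trial is a success if the particle reaches distance $w$ from that point, and a failure otherwise. A failure adds a site to the cluster inside $B(z,a)$. A particle that settles in $B(z,a-3w)$ has had a success. As long as $B(z,a)$ contains at most $N$ occupied sites, each trial succeeds with conditional probability at most $q(w,N)$. On the event in (B.1), at least $N'$ of the first $N+N'$ such trials succeed. This proves the claim.

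We may assume that $\varrho$ is large. Put
$$N_i:=\lceil4^{-i}b_0\varrho^2\rceil,\qquad w_i:=C_5\sqrt{N_i},\qquad a_0:=\varrho,\qquad a_{i+1}:=a_i-3w_i,$$
where $C_5$ is chosen so that $q(w_i,N_i)\le2^{-5}e^{-1}$. Let $I$ be the first index with $N_I\le\varrho^{4/3}$. Then $N_I\ge\varrho^{4/3}/4$, and $a_I\ge\varrho/2$ if $b_0$ is small enough. Since $N_i\le4N_{i+1}$, (B.1) gives
$$\mathbf Q\big(\mathcal N(a_i)\le N_i,\ \mathcal N(a_{i+1})\ge N_{i+1}\big)\le e^{-N_{i+1}}\qquad(i<I).$$
Hence, outside an event of probability $Ce^{-c\varrho^{4/3}}$, the inequality $\mathcal N(\varrho)\le b_0\varrho^2$ implies $\mathcal N(\varrho/2)\le\varrho^{4/3}$.

The cluster connects $z$ to the origin, so $\mathcal N(\varrho/4)\ge\lfloor\varrho/4\rfloor$. Apply (B.1) once more, with $a=\varrho/2$, $w=\varrho/12$, $N=\lfloor\varrho^{4/3}\rfloor$ and $N'=\lfloor\varrho/4\rfloor$. We obtain
$$\mathbf Q\big(\mathcal N(\varrho/2)\le\varrho^{4/3}\big)\le\big(C\varrho^{4/3}e^{-c\varrho^{1/3}}\big)^{\lfloor\varrho/4\rfloor}\le Ce^{-c'\varrho^{4/3}},$$
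and the lemma follows. $\square$
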